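\documentclass{article}
\usepackage[a4paper,margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,enumitem,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\setenumerate[1]{label=(\arabic*)}
\newcommand{\claim}[1]{\par\medskip\noindent\textit{Claim~#1.} }
\newcommand{\cproof}{\par\smallskip\noindent\textit{Proof. }}
\newcommand{\uend}{\hfill$\lrcorner$\par\medskip}
\newcommand{\case}[1]{\par\medskip\noindent\textit{Case #1: }}
\newcommand{\torso}[2]{#1\llbracket#2\rrbracket}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\tO}{\widetilde O}
\newcommand{\CS}{\mathcal S}
\newcommand{\CK}{\mathcal K}
\renewcommand{\hat}{\widehat}

\begin{document}
\title{Isomorphism of Graphs with Excluded Minors\\in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that isomorphism of $n$-vertex graphs with no $K_h$ minor can be decided in randomised time $f(h)\,n^{3/2}(\log n)^{O(1)}$ and in deterministic time $f(h)\,n^{2}(\log n)^{O(1)}$. For graphs with colour classes of bounded size, deterministic near-linear time suffices.

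The algorithm extends the plan of Hopcroft and Tarjan's test for planar graphs to every proper minor-closed class. It splits the graph canonically into highly connected parts and treats these by partition refinement. The second step rests on a rigidity theorem for equitable partitions of graphs with an excluded minor.
\end{abstract}

\section{Introduction}

One of the first uses of triconnected components was Hopcroft and Tarjan's $O(n\log n)$ isomorphism test for planar graphs~\cite{ht72,ht73}, soon improved to linear time by Hopcroft and Wong~\cite{hw74}. Three facts make it work. The decomposition is canonical, it can be computed quickly, and its pieces are rigid: once a few vertices of a 3-connected planar graph are fixed, all others are determined.

For graphs that exclude an arbitrary complete graph $K_h$ as a minor, isomorphism is in polynomial time by a theorem of Ponomarenko~\cite{pon91}, but no algorithm of comparable efficiency is known. Grohe~\cite{gro17} carried out the plan ``decompose, then use rigidity'' for these graphs in a logical setting, where it leads to an exponent that depends on $h$. His quasi-4-connected components~\cite{gro16} came out of that work. He asked whether there are similar decompositions of higher order and whether his own can be computed faster, and he suggested that it could serve algorithms as triconnected components do. Korhonen~\cite{kor25} has since given linear time decompositions of every order. They are not canonical, so they do not directly help with isomorphism. Lokshtanov, Pilipczuk, Pilipczuk, and Saurabh~\cite{lpps22} made the exponent of the isomorphism test independent of $h$. Their algorithm runs in time $f(h)n^{O(1)}$ and builds on their algorithm for bounded tree width, whose dependence on $n$ is $n^5$~\cite{lpps17}.

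We bring the exponent down to $3/2$.

\begin{theo}[Isomorphism Theorem]\label{theo:iso}
There is a computable function $f$ such that isomorphism of vertex-coloured $n$-vertex graphs with no $K_h$ minor can be decided
\begin{enumerate}
\item in time $f(h)\,n^{3/2}(\log n)^{O(1)}$ by a randomised algorithm that never accepts non-isomorphic graphs and rejects isomorphic graphs with probability at most $1/n$;
\item in time $f(h)\,n^{2}(\log n)^{O(1)}$ by a deterministic algorithm.
\end{enumerate}
If no colour is used more than $b$ times, then $n^{3/2}$ and $n^2$ can be replaced by $n\sqrt b$ and $nb$, respectively.
\end{theo}

This falls short of near-linear time, and the loss occurs in just one place. From time to time the algorithm must choose a root vertex, and it has to try many candidates. The work for each candidate is near-linear.

Our replacement for the rigidity of 3-connected planar graphs concerns \emph{colour refinement}, the procedure that keeps splitting colour classes until any two vertices of the same colour have equally many neighbours of each colour. Consider a highly connected part of a graph with no $K_h$ minor, and give boundedly many of its vertices their own colours. We prove that colour refinement then leaves only classes of bounded size in this part. If the vertices are chosen well, the classes with more than one element moreover form a graph of bounded tree width. This Rigidity Theorem is our second main result; its precise form is Theorem~\ref{theo:rig}. Its proof uses flows and grids, and it needs neither embeddings nor the graph minor structure theorem.

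\subsection{Related work}

Kawarabayashi~\cite{kaw15} announced a linear time isomorphism test for bounded genus. We know of no earlier subquadratic test that covers every class of bounded tree width. Grohe, Neuen, and Wiebking~\cite{gnw23} test isomorphism of graphs with no $K_h$ minor in time $n^{\operatorname{polylog}h}$, which is better than our bound when $h$ is large. They show that a connected union of large colour classes has few neighbours in singleton classes. Lemma~\ref{lem:rank} is a strengthening of this idea from neighbours to disjoint paths.

The division of a highly connected graph with an excluded minor into a rigid part and a part of bounded tree width appears in~\cite{lpps22}. What we add is that colour refinement finds such a division. For 3-connected planar graphs, the corresponding fact was used by Kiefer, Ponomarenko, and Schweitzer~\cite{kps19}.

Canonical decompositions of 3- and 4-connected graphs were found in~\cite{ck23,kp25}. Our decomposition instead combines the ``chips'' of Cygan et al.~\cite{clpps19} with two ideas from~\cite{lpps17}: cutting along all extremal minimum separators at once, and first removing separators whose vertices are pairwise highly connected. Our task is to carry out these steps in near-linear time and logarithmic depth. Sampling roots in both graphs until two samples match is a known technique; see Anders and Schweitzer~\cite{as21}.

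\section{Preliminaries}\label{sec:prel}

For standard facts on flows, minors, tree decompositions, and brambles, see~\cite{die17}. Graphs are finite and simple. They may carry integer vertex colours, which isomorphisms must preserve. We identify components with their vertex sets. For $C\subseteq V(G)$, we write $N(C)$ for the set of neighbours outside $C$, and $N[C]:=C\cup N(C)$. The graph $G_C$ has vertex set $N[C]$ and all edges with an end in $C$. The \emph{torso} $\torso GX$ arises from $G[X]$ by making $N(C)$ a clique for every component $C$ of $G\setminus X$.

A \emph{grid of order $w$} in $G$ is a minor model of the $w\times w$ grid. Its rows and columns are unions of branch sets. It is a \emph{$Y$-grid} if every branch set meets $Y$. If $G\setminus Y$ has no edges, merging $2\times2$ blocks turns a grid of order $2w$ into a $Y$-grid of order $w$.

A \emph{separation} is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its order is $|A\cap B|$. A set $S$ is \emph{$k$-well-linked} if every separation of order $j\le k$ has a side with at most $j$ vertices of $S$, and \emph{well-linked} if this holds for all $k$.

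\begin{lem}\label{lem:big}
If $S$ is $k$-well-linked, $|S|>3k$, and $|X|\le k$, then some component of $G\setminus X$ contains all but at most $k$ vertices of $S$.
\end{lem}

\begin{proof}
Add components to $X$ one at a time until the union has more than $k$ vertices of $S$. The remaining components have at most $k$. So the last component added has more than $k$, and then its complement has at most $k$.
\end{proof}

We say that $Y$ is \emph{$(q,k)$-tied} to $T$ if for every $X$ with $|X|\le k$ some component of $G\setminus X$ meets $T$ and contains all but at most $q$ vertices of $Y$. This is our notion of a highly connected part. Like quasi-4-connectivity, it tolerates separations that cut off little.

We fix $h\ge3$. ``Bounded'' and the $O$-notation allow a computable dependence on $h$ and on other fixed parameters, and $\tO$ also hides an absolute power of $\log n$. Time is \emph{near-linear} if it is $\tO$ of the input size. A construction is \emph{canonical} if it commutes with isomorphisms. We use the following results.

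\begin{enumerate}[label=(P\arabic*)]
\item\label{p:mader} There is a $d=d(h)$ such that every graph $G$ with no $K_h$ minor has at most $d|G|$ edges~\cite{mad67}.
\item\label{p:grid} Graphs with no grid of order $w$ have tree width bounded in terms of $w$~\cite{rs86}. If they also exclude $K_h$, the bound is linear in $w$~\cite{dh08}. For fixed $w$, a tree decomposition of width at most $w$ can be found in linear time if there is one~\cite{bod96}.
\item\label{p:lean} For fixed $k$, a tree decomposition of adhesion at most $k$ whose bags are $k$-well-linked in $G$ can be computed in linear time~\cite{kor25}. (Take a $(k+1)$-lean decomposition.)
\item\label{p:elem} For fixed $k$, a given set $U\subseteq V(G)$ can be partitioned in linear time so that two vertices are in different parts if and only if they can be separated by deleting at most $k$ elements of $E(G)\cup(V(G)\setminus U)$~\cite{kor25}.
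\item\label{p:imp} For fixed $k$ and $v\notin F\subseteq V(G)$, there are at most $4^k$ inclusionwise maximal connected sets $C$ with $v\in C$, $C\cap F=\emptyset$, and $|N(C)|\le k$, and they can be listed in linear time. (They are given by important separators between $v$ and a new vertex adjacent to $F$; see~\cite[Chapter~8]{cfk15}.)
\end{enumerate}

By~\ref{p:mader}, if $G$ has no $K_h$ minor and $C_1,\ldots,C_c$ are components of $G\setminus T$ with more than $2d$ neighbours each, then $\sum_i|N(C_i)|\le d(c+|T|)$. Hence
\begin{equation}\label{eq:sparse}
c\le|T|\qquad\text{and}\qquad\sum_i|N(C_i)|\le2d|T|.
\end{equation}

\section{Equitable Partitions}

\subsection{Basic Facts}\label{sec:basic}

A partition of $V(G)$ into \emph{classes} is \emph{equitable} if any two vertices of the same class have equally many neighbours in each class. Colour refinement computes the coarsest equitable refinement of a given colouring, with a canonical numbering of the classes, in near-linear time~\cite{bbg17}. To \emph{individualise} a vertex is to give it a colour of its own.

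Fix an equitable partition. A class is \emph{trivial} if it has one element, and $D$ always denotes the union of the trivial classes. The \emph{quotient} $Q$ has the classes as vertices, two being adjacent if an edge of $G$ joins them. We identify a union of classes with the corresponding subset of $V(Q)$. For a subgraph $F\subseteq Q$, let $\hat F\subseteq G$ consist of the classes of $F$ and all edges between classes adjacent in $F$.

Adjacent classes span a biregular bipartite graph. So a path in $Q$ can be \emph{lifted} to $G$ from any vertex of its first class. If we start at a uniformly random vertex and always move to a uniformly random neighbour in the next class, then every vertex of this \emph{random lift} is uniformly distributed in its class.

If $F$ is connected, then every component of $\hat F$ meets every class of $F$. In particular, $\hat F$ is connected if $F$ also contains a trivial class. Now suppose that $Q$ has a minor of minimum degree $\delta$. Contracting the components of $\hat F$ for all its branch sets $F$ gives a minor of $G$ of minimum degree at least $\delta$. Thus if $G$ has no $K_h$ minor, then $Q$ has no $K_{2d+2}$ minor.

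\subsection{Wires}

Disjoint paths in $Q$ have disjoint lifts. We need a similar statement for paths that meet, any number of times, in large classes.

Let $t\ge2$. A \emph{$t$-system} consists of a linear order on the classes and increasing paths $W_1,\ldots,W_m$ in $Q$, called \emph{wires}, such that every class on two wires has at least $t$ vertices. A \emph{route} is a path in $G$ each of whose steps leads from a class to its successor on some wire. A \emph{random start} is a tuple $(x_1,\ldots,x_m)$ of independent vertices, with $x_i$ uniform in the first class of $W_i$. A \emph{random end} is defined in the same way with the last classes.

\begin{lem}\label{lem:couple}
In a $t$-system of $m$ wires, a random start $x$ and a random end $y$ can be coupled so that, with probability at least $1-m^2/t$, there are $m$ disjoint routes from $\{x_1,\ldots,x_m\}$ to $\{y_1,\ldots,y_m\}$.
\end{lem}

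\begin{proof}
We add the wires one at a time. Suppose that $x_i,y_i$ have been chosen for $i<j$ and that there are $j-1$ disjoint routes between them in the system $W_1,\ldots,W_{j-1}$. Let $\mu,\nu$ be the uniform distributions on the first and last class of $W_j$. Call $(u,v)$ \emph{good} if the choice $x_j=u$, $y_j=v$ allows $j$ disjoint routes in $W_1,\ldots,W_j$.

Suppose that $U\times V$ contains no good pair. An augmenting path would keep the old starts and ends and add a good pair. So by Menger's theorem some set $X$ of $j-1$ vertices meets all routes from $U\cup\{x_i\mid i<j\}$ to $V\cup\{y_i\mid i<j\}$. This set lies on the old routes. Hence each of its vertices that is in a class of $W_j$ is in a class of size at least $t$, and the random lift of $W_j$ meets $X$ with probability at most $m/t$. It meets $X$ whenever it starts in $U$ and ends in $V$. Thus
\[
\mu(U)+\nu(V)\le1+m/t.
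\]
By the max-flow min-cut theorem, $\mu$ and $\nu$ therefore have a coupling that is good with probability at least $1-m/t$. We draw $(x_j,y_j)$ from it, or from any coupling if an earlier step has failed. Given the past, each of $x_j,y_j$ is uniform. So $x$ is a random start and $y$ a random end.
\end{proof}

The lemma gives no control over which start is joined to which end. We now gain this control by intervening at boundedly many classes.

\begin{lem}[Routing Lemma]\label{lem:route}
For every $m$ there is a $c(m)$ with the following property. If $x$ is a random start of a $t$-system of $m$ wires, then with probability at least $1-c(m)/t$ there are $m$ disjoint routes, the $i$th leading from $x_i$ to the last class of $W_i$.
\end{lem}

\begin{proof}
Extend each wire by a new trivial class, completely joined to its last class, and put the new classes at the end of the order. Permutations of $[m]$ act from the right. For a class $K$, let $\Sigma_K$ be the group of all permutations of the indices of the wires through $K$. Let $\Pi$ be the product of the sets $\Sigma_K$ in increasing order of $K$. It contains every $\Sigma_K$, and in particular the identity. We prove by induction on $|\Pi|$ that, with probability $1-O(1/t)$,
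\begin{itemize}
\item[$(*)$] for every $\sigma\in\Pi$ there are disjoint routes from the $x_i$ to the ends of the $W_{i\sigma}$.
\end{itemize}
As $|\Pi|\le m!$, the constant will depend only on $m$. If $|\Pi|=1$, the wires are disjoint and we lift them.

Otherwise let $K$ be the first class such that the product $\Pi'$ over the classes after $K$ differs from $\Pi$. Then $\Pi'\subsetneq\Pi=\Sigma_K\Pi'$. Moreover $\Lambda\Pi=\Pi$, where $\Lambda$ is the group generated by the $\Sigma_{K'}$ with $K'<K$.

Cut each wire into a prefix, formed by the classes up to and including $K$, and a nonempty suffix. Apply Lemma~\ref{lem:couple} to the nonempty prefixes, obtaining ends $y_i$. For $\alpha\in\Sigma_K$, let $x^\alpha_{i\alpha}$ be a uniformly random neighbour of $y_i$ in the first class of the suffix of $W_{i\alpha}$. If the prefix of $W_i$ is empty, let $x^\alpha_i:=x_i$. For each fixed $\alpha$, the tuple $x^\alpha$ is a random start for the suffixes. So with probability $1-O(1/t)$ the routes for the prefixes exist and all $x^\alpha$ satisfy $(*)$ for $\Pi'$. Assume that this is so.

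Say the prefix routes join $x_i$ to $y_{i\lambda}$, where $\lambda$ fixes the indices of empty prefixes. Let $I$ be an orbit of $\Lambda$. A route starting at $x_i$ with $i\in I$ stays on the wires of $I$ and stops if it reaches $K$. Every $y_j\notin K$ with $j\in I$ is the end of such a route. So the number of these routes that end in $K$ equals the number of wires of $I$ through $K$. This means that $\lambda\in\Lambda\Sigma_K$, and hence $\Pi=\lambda\Sigma_K\Pi'$. Given $\sigma\in\Pi$, write $\sigma=\lambda\alpha\sigma'$ accordingly. Follow the prefix routes, step to $x^\alpha$, and continue along the routes for $\sigma'$.
\end{proof}

\subsection{Paths to the Trivial Classes}

\begin{lem}\label{lem:rank}
There is an $r=r(h)$ such that, for every equitable partition of a graph with no $K_h$ minor and every class $Z$, some set of fewer than $r$ vertices meets all paths from $Z$ to $D$.
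\end{lem}

\begin{proof}
Let $p:=\binom h2$ and $m:=h^{3h+1}$, let $t$ be large in terms of $m$, and let $r:=tmh^{2h}$. Suppose that there is no such set. Then $|Z|\ge t$. In $Q$, give classes of size less than $t$ capacity $1$ and all others infinite capacity. Every cut between $Z$ and $D$ has capacity at least $r/t$. Take an integral flow of this value without directed cycles and decompose it into paths. We obtain a $t$-system of $mh^{2h}$ wires from $Z$ to distinct trivial classes, which we may put last in the order.

Let $Z_0:=Z$, and let $I_0$ be the set of all wires. For $i<2h$, let $Z_{i+1}$ be the last class that lies on at least $|I_i|/h$ wires of $I_i$, and let $I_{i+1}$ consist of exactly $|I_i|/h$ of these. Let $F_i$ be the union of the parts of the wires of $I_i$ that lie between $Z_i$ and $Z_{i+1}$ in the order, inclusively. It is connected.

\claim1 $\hat F_i$ has fewer than $h$ components. In particular, $Z_i<Z_{i+1}$.

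\cproof Consider the parts of the wires of $I_i$ after $Z_{i+1}$. No $h-1$ classes meet all of them. So their union contains $h$ disjoint paths $P$ from neighbours of $F_i$ to trivial classes. Each $\hat P$ is connected and adjacent to every component of $\hat F_i$. If there were $h$ components, $G$ would have a $K_{h,h}$ minor and thus a $K_h$ minor.\uend

From now on we keep only the $m$ wires of $I_{2h}$. They all pass through $Z_0,\ldots,Z_{2h}$.

\claim2 There is a $t$-system of $2p$ wires that start in $Z_{2h}$ and form $p$ pairs, as follows. The wires of a pair end in the same class, and every vertex of this class has a neighbour in a connected set belonging to the pair. These $p$ sets are disjoint, lie after $Z_{2h}$, and avoid the classes of the system.

\cproof Cut off the wires before $Z_{2h}$. Let $E_i$ be the last class that $W_i$ shares with another wire, and let $P_i$ be the rest of $W_i$ after $E_i$. Then $\hat P_i$ is connected and contains a neighbour of every vertex of $E_i$. If $E_i$ lies on $W_j$ for some $j\ne i$, we can form a pair by ending both wires at $E_i$. Take a maximal family of disjoint pairs of this kind, and suppose that it has fewer than $p$ members.

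The classes $E_i$ of the unpaired wires are then distinct, and each lies on a paired wire. As $m\ge4p^2+2p$, some paired wire $W$ contains $2p$ of them. Group these into $p$ consecutive pairs $E_i<E_j$. For each, take $W_j$ up to $E_j$, and take $W_i$ up to $E_i$ followed by $W$ up to $E_j$. A class shared by two new wires was shared by two old ones.\uend

Apply Lemma~\ref{lem:couple} to the $m$ wires between $Z_0$ and $Z_{2h}$. Apply Lemma~\ref{lem:route} to the system of Claim~2, once for each way of taking $2p$ of the resulting ends $y_1,\ldots,y_m$ as its start. As $t$ is large, with positive probability all these applications succeed. Fix such an outcome. Each of the $m$ routes from $Z_0$ to $Z_{2h}$ visits every $Z_i$, and its segment from $Z_i$ to $Z_{i+1}$ lies in $\hat F_i$.

\claim3 The classes up to $Z_{2h}$ contain $h$ disjoint connected sets with $h$ of the $y_j$ each.

\cproof We go through the disjoint graphs $\hat F_0,\hat F_2,\ldots,\hat F_{2h-2}$, keeping a set $J$ of routes, initially all of them. By Claim~1, some component of the current graph contains the segments of at least $|J|/h$ routes of $J$. Partition it into connected parts, each containing exactly one of these segments, and contract the parts.

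Let $\Delta$ be the maximum degree of the resulting connected graph. Suppose that $\Delta\le|J|/h^3$. In a rooted spanning tree, a minimal rooted subtree with at least $h$ vertices has at most $h\Delta$ vertices, so we can cut off $h$ such subtrees in turn. The corresponding parts, extended along their routes to $Z_{2h}$, prove the claim. Otherwise we set aside a part of degree $\Delta$ and replace $J$ by the routes of its neighbours.

If this happens $h$ times, at least $h$ routes remain. Each of them, together with its parts, is adjacent to the $h$ parts set aside. This is a $K_{h,h}$ minor, a contradiction.\uend

Assign a pair of Claim~2 to every two sets of Claim~3, and start its wires at unused vertices $y_j$ of these two sets. The routes given by Lemma~\ref{lem:route}, together with the connected sets of the pairs, join every two of the sets disjointly. So $G$ has a $K_h$ minor.
\end{proof}

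\section{Rigidity}

We first state the result of this section and then collect the facts about grids that its proof needs.

\begin{theo}[Rigidity Theorem]\label{theo:rig}
There is a $k=k(h)$ such that for every $q$ there is a $w$ with the following property. Let $G$ be a graph with no $K_h$ minor, with an equitable partition, and let $Y$ be a union of classes that is $(q,k)$-tied to $D$.
\begin{enumerate}
\item Every class in $Y$ has at most $q$ vertices.
\item Suppose that $G$ has a separation $(A,B)$ with $A\cap B\subseteq D$ such that both sides are unions of classes and contain $Y$-grids of order $w$. Then $Q\setminus D$ has no $Y$-grid of order $w$.
\end{enumerate}
\end{theo}

Some hypothesis is needed in (2). For the orbits of the reflection of a large planar graph in its equator, the nontrivial classes form a whole hemisphere.

\subsection{Paths in Grids}

Two disjoint sets of integers \emph{interlace} if there are $a<b<c<e$ with $a,c$ in one set and $b,e$ in the other.

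\begin{lem}\label{lem:noncross}
Let $I_1,\ldots,I_p\subseteq[m]$ be disjoint, no two interlacing. A grid of order $m$ contains disjoint connected sets, the $i$th including the top branch sets of the columns in $I_i$.
\end{lem}

\begin{proof}
For $I=I_i$, let $\ell:=\max I-\min I+1$. Take the columns of $I$ down to row $\ell$, and the part of row $\ell$ between them. If the ranges of two sets overlap, then one lies between consecutive elements of the other and has smaller $\ell$.
\end{proof}

\begin{lem}\label{lem:subgrid}
Suppose that there are $2m$ disjoint paths from a set $R$ to distinct rows of a grid of order at least $8m^2$. Then there are a subgrid $\Gamma$ of order $m$ and $m$ disjoint paths avoiding $\Gamma$, the $j$th leading from $R$ to a neighbour of the $j$th top branch set of $\Gamma$.
\end{lem}

\begin{proof}
Choose the given paths with minimum total length. Then they meet only the rows in which they end, so they avoid some $2m$ consecutive rows. Let $\Gamma$ be formed by the lower $m$ of these rows and the first $m$ columns. In the branch set above its $j$th top branch set, choose a vertex $z_j$ adjacent to the latter.

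Let $|X|<m$. Then $X$ misses one of the paths together with its end row, one column to the right of $\Gamma$, one of the $m$ rows above $\Gamma$, and one of the first $m$ columns. These connect $R$ to some $z_j$ outside $\Gamma$ and $X$. Now apply Menger's theorem.
\end{proof}

\begin{lem}\label{lem:cross}
Let $F\subseteq Q$ be a tree with four leaves, all trivial. Suppose that its vertices of degree at least $3$, and all classes between them, are nontrivial. Then for every pairing of the leaves, $\hat F$ has two disjoint paths joining the pairs.
\end{lem}

\begin{proof}
If the two paths in $F$ are disjoint, lift them. Otherwise they share a path $P$ of nontrivial classes, possibly a single class. The random lift of $P$ contains any given vertex with probability at most $1/2$. So by Menger's theorem $\hat P$ has two disjoint paths between its end classes. Extend these by lifts of the four remaining branches of $F$, according to the pairing.
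\end{proof}

\subsection{Proof of the Rigidity Theorem}

Let $g:=h^3$, $m:=(4g)^2$, $k:=4mr$, and $w:=32m^2+q$, with $r$ from Lemma~\ref{lem:rank}. Let $\mathcal X$ be a set of fewer than $4m$ classes. By that lemma, at most $k$ vertices separate their union from $D$. As $Y$ is tied to $D$, it follows that
\begin{itemize}
\item[$(\dagger)$] some connected set avoids the classes in $\mathcal X$ and contains all but at most $q$ vertices of $Y$.
\end{itemize}
For a single class this proves (1).

For (2), suppose that $\Gamma_2$ is a $Y$-grid of order $w$ in $Q\setminus D$. Without loss of generality it lies in $B\setminus A$. Split all classes in $A$ into trivial ones. The partition remains equitable, because $A\cap B\subseteq D$, and from now on $Q$ and $(\dagger)$ refer to the new partition. The $Y$-grid $\Gamma_1$ in $G[A]$ is now a grid of trivial classes in $Q$.

Choose a class of $Y$ in every row of each grid. By $(\dagger)$, fewer than $4m$ classes cannot separate the two chosen sets, so there are $4m$ disjoint paths between them in $Q$. Lemma~\ref{lem:subgrid} gives a subgrid $\Gamma_2'$ of $\Gamma_2$ of order $2m$, with paths to distinct rows of $\Gamma_1$. A second application, in $Q\setminus\Gamma_2'$, gives a subgrid $\Gamma_1'$ of $\Gamma_1$ and $m$ disjoint paths that join distinct top branch sets of $\Gamma_1'$ to distinct top branch sets of $\Gamma_2'$ and otherwise avoid both. By the Erd\H os--Szekeres theorem, $4g$ of these paths arrive at the two grids in the same or in opposite order. Denote their ends in $\Gamma_1'$, from left to right, by
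\[
a_1,\ldots,a_{2g},b_{2g},\ldots,b_1.
\]
Apply Lemma~\ref{lem:noncross} in $\Gamma_2'$. We get disjoint trees $F_1,\ldots,F_g\subseteq Q$, where $F_i$ has leaves $a_{2i-1},a_{2i},b_{2i},b_{2i-1}$ and meets $\Gamma_1'$ only in these. The branching vertices of $F_i$ and the path between them lie in $\Gamma_2'$. By Lemma~\ref{lem:cross}, the connected graph $\hat F_i$ contains disjoint paths from $a_{2i-1}$ to $b_{2i}$ and from $a_{2i}$ to $b_{2i-1}$.

This is a grid with a row of crosses, which is well known to have a large complete minor~\cite{rs95}. Here is the argument. Form $\binom h2$ consecutive blocks of $h-1$ trees. In each block take both paths from one tree and one path from every other. The resulting $h$ paths from the $a$-side to the $b$-side perform one adjacent transposition of our choice. Using Lemma~\ref{lem:noncross} in $\Gamma_1'$, join each block to the next by $h$ nested paths, alternately on the $b$-side and on the $a$-side. This gives $h$ disjoint paths in $G$. We can choose the transpositions so that every two of them are exchanged in some $\hat F_i$. As $\hat F_i$ is connected, they can be joined there. Hence $G$ has a $K_h$ minor, a contradiction.\qed

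\section{Canonical Decompositions}

For the rest of the paper, $k$ is the number from Theorem~\ref{theo:rig}, and
\[
q:=2k+(2k)^24^{2k},\qquad s:=q+2d.
\]

\subsection{Chips}

Let $S\subseteq V(J)$, and let $j<|S|$, where $j$ and $|S|$ are bounded. Following~\cite{clpps19}, a \emph{$j$-chip} is an inclusionwise maximal connected set $C\subseteq V(J)\setminus S$ with $|N(C)|\le j$. The \emph{$j$-core} consists of the vertices in no chip and the neighbourhoods of all chips. (The set $R^{(0)}$ in~\cite{gro16} is formed in the same way.) Parts (1) and (2) of the next lemma are essentially from~\cite{clpps19}.

\begin{lem}\label{lem:chips}
\begin{enumerate}
\item If $|X|\le j$, then $X$ and the components of $J\setminus X$ that avoid $S$ together contain at most $j+j^24^j$ vertices of the core.
\item After deleting the core, every component has at most $j+j^24^j$ neighbours.
\item The chips can be listed in near-linear time.
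\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $v$ be a core vertex in such a component $C$. As $C$ lies in a chip, $v\in N(C')$ for some chip $C'$. If $C'$ avoided $X$, it would be a proper subset of $C$, contrary to its maximality. By~\ref{p:imp}, at most $j4^j$ chips meet $X$. For (2), note that each component lies in a chip $C$, and apply (1) to $N(C)$.

For (3), make $S$ a clique and apply~\ref{p:lean} with parameter $j$. Let $B$ be a bag containing $S$. Every component of $J\setminus B$ has at most $j$ neighbours. Every chip $C$ satisfies $|N[C]\cap B|\le j$, because $S$ lies outside $C$.

A \emph{cell} is either a single vertex of $B$ or the union of all components of $J\setminus B$ with a given neighbourhood. If a cell of the second kind meets $N[C]$, then it meets $N(C)$ or its neighbourhood is a subset of $N[C]\cap B$. So $N[C]$ meets at most $\Delta:=2j+2^j$ cells, and every cell meeting $C$ is adjacent to at most $\Delta$ cells.

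For $v\in B\setminus S$, let $R_v$ be the union of the cells that can be reached from $v$ in at most $\Delta$ steps using only cells of degree at most $\Delta$. All chips containing $v$ lie in $R_v$. So~\ref{p:imp}, applied to $J_{R_v}$ with $S\cup N(R_v)$ forbidden, lists them. Every cell lies in boundedly many $R_v$, which gives the time bound. The remaining chips are the components of $J\setminus B$ that lie in no chip found so far.
\end{proof}

\subsection{One Step of the Decomposition}

The uncrossing argument in the next proof is from~\cite{lpps17}.

\begin{lem}\label{lem:step}
Let $J$ be a graph such that, for every set $T$, at most $|T|$ components of $J\setminus T$ have more than $s$ neighbours. Given a set $T_0$ of bounded size, we can compute canonically and in near-linear time sets $T_0\subseteq T\subseteq\beta$ such that
\begin{enumerate}
\item $|T|$ is bounded;
\item every component of $J\setminus\beta$ has at most $s$ neighbours;
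\item boundedly many components $L$ of $J\setminus T$ meet $\beta$, and for each of them $\beta\cap L$ is $(q,k)$-tied to $T$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $T:=T_0$. Call a component $C$ of $J\setminus T$ \emph{bad} if $S:=N(C)$ has more than $s$ vertices and is not well-linked in $J_C$. For such a $C$, consider all pairs $(S_1,S_2)$ with $S_1\cup S_2=S$. Among the separations $(A,B)$ of $J_C$ of minimum order with $S_1\subseteq A$ and $S_2\subseteq B$, take the unique one closest to $S_1$. Add all their separators to $T$.

We claim that every new component within $C$ has fewer than $|S|$ neighbours. Add the separators one at a time, beginning with one of order less than both $|S_1|$ and $|S_2|$; it exists because $S$ is not well-linked. A component in $A\setminus B$ then has at most $|A\cap B|+|S|-|S_2|<|S|$ neighbours, and the other side is symmetric. Now let $C'$ be a current component and $(A,B)$ the next separation. Comparing it with $(A\cup N[C'],B\setminus C')$ gives $|A\cap B\cap C'|\le|N(C')\setminus A|$. A new component in $C'\setminus B$ has its neighbours in $(N(C')\cap A)\cup(A\cap B\cap C')$, so it has at most $|N(C')|$ of them. Again the other side is symmetric, and the claim follows.

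We treat all bad components simultaneously and repeat. After at most $|T_0|$ rounds none is left, and $|T|$ is bounded by the hypothesis on $J$. Let $\beta$ consist of $T$ and, for every component $L$ with more than $s$ neighbours, the $2k$-core of $J_L$ with respect to $N(L)$. Then (2) follows from Lemma~\ref{lem:chips}(2). For (3), let $|X|\le k$. By Lemma~\ref{lem:big}, some component $M$ of $J_L\setminus X$ contains all but at most $k$ vertices of $N(L)$. By Lemma~\ref{lem:chips}(1), applied to $X\cup(N(L)\setminus M)$, at most $q$ core vertices lie outside $M$.
\end{proof}

To make the recursion shallow, we shall include the following set in $T_0$.

\begin{lem}\label{lem:land}
Given a connected graph $J$ and a nonempty set $R\subseteq V(J)$, we can compute canonically and in near-linear time a set $R^*\supseteq R$ of size at most $|R|+4s$ such that every $C\subseteq V(J)\setminus R^*$ with $|C|\ge|J|/2$ and $|N(C)|\le s$ has a neighbour in $R^*$.
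\end{lem}

\begin{proof}
Let $\nu:=|J|$, and put $4\nu$ tokens on every vertex. Process the vertices by decreasing distance from $R$. A vertex that lies in $R$ or holds at least $\nu^2/s$ tokens joins $R^*$ and keeps its tokens. Any other vertex divides its tokens equally among its neighbours closer to $R$ and discards the remainder, which is less than $\nu$. As there are $4\nu^2$ tokens, at most $4s$ vertices are added to $R$. At least $3\nu|C|>\nu^2$ tokens leave $C$. So some vertex of $N(C)$ receives more than $\nu^2/s$ and belongs to $R^*$.
\end{proof}

\subsection{Tight Separators}

Lemma~\ref{lem:land} needs a small canonical set $R$ to start from, and the rim of a wheel has none. In this section we separate off, once and for all, the places where this problem can occur.

Let $H$ be connected and $\kappa:=k+s$. A set $S$ is \emph{tight} if $|S|\le s$ and no two of its vertices can be separated by deleting at most $\kappa$ other vertices. A \emph{full component} of $S$ is a component $C$ of $H\setminus S$ with $N(C)=S$. A full component of a tight set $S$ is \emph{peripheral} if it has at most half of all the vertices in full components of $S$. The \emph{centre} of $H$ is the set of vertices in no peripheral set.

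\begin{lem}\label{lem:centre}
Let $Z$ be the centre of $H$.
\begin{enumerate}
\item The components of $H\setminus Z$ are peripheral. In particular, they have at most $|H|/2$ vertices, and $Z\neq\emptyset$.
\item No tight set separates two vertices of $Z$.
\item $Z$ can be computed in near-linear time.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), it suffices to show that peripheral sets $C_1,C_2$ that meet or are adjacent are nested. If not, then $C_1$ meets $N(C_2)$ and $C_2$ meets $N(C_1)$. As $N(C_2)$ is tight, it is contained in $N[C_1]$. So the other full components of $N(C_1)$ avoid $N(C_2)$ and are adjacent to $C_2\cap N(C_1)$. They therefore lie in $C_2$, and $|C_2|>|C_1|$. By symmetry this is a contradiction.

For (2), pass to a minimal subset that separates the two vertices. Both then lie in full components, and the smaller of these is peripheral.

For (3), apply~\ref{p:lean} with parameter $\kappa$, and contract tree edges until no bag is contained in another. As a bag $B$ is $\kappa$-well-linked, for every $S\subseteq B$ with $|S|\le\kappa$ the set $B\setminus S$ lies in one component of $H\setminus S$. For a directed tree edge $e$ with adhesion set $X_e$ and bag $B$ at its head, let $M_e$ be the component of $H\setminus X_e$ containing $B\setminus X_e$. The same observation, for $S=N(M_e)$, shows that $N(M_e)=X_e$.

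Every peripheral set is some $M_e$. Indeed, let $S$ be tight with at least two full components. Any two of its vertices share a bag, so $S$ lies in a bag. Some full component $C$ avoids this bag. If $e$ is the edge by which we enter the subtree of bags meeting $C$, coming from this bag, then $C=M_e$. The bag at the head of $e$ contains $S$ and avoids all other full components, so the argument applies to these as well.

Next we compute sizes. Let $\bar e$ be the reverse of $e$, and let $V_e$ be the set of vertices outside $X_e$ on the head side of $e$. For $S\subseteq X_e$, let $\omega(e,S)$ be the total size of the components of $H[V_e]$ with neighbourhood $S$. Apart from $M_e$, the components of $H[V_e]$ are exactly those components of the graphs $H[V_f]$ whose neighbourhood lies in $X_e$, where $f\neq\bar e$ ranges over the edges leaving the head of $e$. So $|M_e|$ and all $\omega(e,S)$ are determined by $|V_e|$ and the boundedly many sums $\sum_f\omega(f,S)$. Keeping these sums in a dictionary at every node, we get all values in one pass up the tree and one pass down. If $X_e$ is tight, then $M_e$ is peripheral exactly if $2|M_e|\le\omega(e,X_e)+\omega(\bar e,X_e)$.

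To test tightness, take $O(\log|H|)$ sets $U$ that induce all subsets on every set of at most $\kappa+2$ vertices; they can be constructed in near-linear time~\cite{nss95}. Two nonadjacent vertices can be separated by at most $\kappa$ others if and only if~\ref{p:elem} puts them in different parts for some $U$ containing both. Finally, go through the peripheral $M_e$ by decreasing size, and explore each one unless a vertex of it has been visited before.
\end{proof}

\subsection{Separating Two Grids}

The last lemma of this section supplies the separation needed in Theorem~\ref{theo:rig}(2). We shall apply it to canonically numbered graphs, on which every deterministic algorithm is canonical.

\begin{lem}\label{lem:split}
For all $h'$ and $w$ there are an $\ell$ and a near-linear time algorithm that, given a graph $H$ with no $K_{h'}$ minor and $\tw(H)>\ell$, finds a set $C$ with $|N(C)|\le\ell$ such that both $H[N[C]]$ and $H\setminus N[C]$ have tree width at least $w$.
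\end{lem}

\begin{proof}
In this proof $d:=d(h')$. Let $a:=128d^2$ and $c:=2a^2$. Call a connected set $A$ \emph{fat} if
\[
\tw(H[N[A]])\ge\max\{w,|N(A)|/c\}.
\]
Let $A$ be an inclusionwise minimal fat set.

\claim1 Every connected $B\subsetneq A$ has a subset $X_B$ of size at most $|N(B)|^{3/2}$ such that all components of $H[B\setminus X_B]$ have at most $cw$ neighbours.

\cproof We use induction on $j:=|N(B)|$ and may assume $j>cw$. As $B$ is not fat, $H[N[B]]$ has a tree decomposition with bags of size at most $2j/c$. Deleting the union $X$ of at most $a$ suitable bags leaves at most $j/a$ vertices of $N(B)$ in each component, and $|X|\le j/a$. So every component of $H[B\setminus X]$ has at most $2j/a$ neighbours. Let $j_1,j_2,\ldots$ be those of these numbers that exceed $cw$. By~\eqref{eq:sparse}, their sum is at most $4dj$. Induction gives a set of size at most $j/a+4dj\sqrt{2j/a}\le j^{3/2}$.\uend

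\claim2 $|N(A)|\le j_0$ for some $j_0$ depending only on $h'$ and $w$.

\cproof Let $j:=|N(A)|\ge1$. Delete one vertex of $A$ and apply Claim~1 to the resulting components. By~\eqref{eq:sparse} we get a set $X\supseteq N(A)$ of size $O(j^{3/2})$ such that every component of $H[A\setminus X]$ has at most $cw$ neighbours. These components are not fat, so their tree width is less than $w$. Contracting them turns $H[N[A]]$ into a graph in which $X$ meets every edge. Its grids have order $O(j^{3/4})$, so by~\ref{p:grid} its tree width is $O(j^{3/4})$. Replace each contracted vertex in the bags by its neighbourhood, and attach a decomposition of its component with this neighbourhood added to all bags. Hence $j/c\le\tw(H[N[A]])=O(j^{3/4})$, and $j$ is bounded.\uend

Let $j_1:=j_0+w$. If $\ell$ is large, a large bag from~\ref{p:lean} gives us a $j_1$-well-linked set $U$ of size $3j_1+1$, and some component of $H\setminus U$ is fat. By Claim~2, a minimal fat subset of it lies in a $j_0$-chip with respect to $U$. So by Lemma~\ref{lem:chips} and~\ref{p:grid} we can find a chip $C$ with $\tw(H[N[C]])\ge w$. If $\tw(H\setminus N[C])<w$, then deleting $N(C)$ and one bag leaves at most $|U|/2$ vertices of $U$ in each component. This contradicts Lemma~\ref{lem:big}.
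\end{proof}

\section{The Isomorphism Test}

Let $G$ be the disjoint union of the two input graphs. A \emph{piece} is a connected set $C$ with $|N(C)|\le2s$. Some vertices of $N[C]$ may be \emph{marked}; we treat marks as part of the colouring. For a piece and an ordering of $N(C)$ we shall compute an integer \emph{code}. Codes are \emph{sound} if equal codes imply an isomorphism of the graphs $G_C$ that respects the orderings, and \emph{exact} if the converse holds as well. One global dictionary gives integer names to sequences of integers, in time near-linear in their length. Thus we may freely use sequences and multisets as codes.

\subsection{Combining Codes}

A \emph{split} of a piece $C$ is a pair $(T,\beta)$ with the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item $N(C)\subseteq T\subseteq\beta\subseteq N[C]$, and $|T|$ is bounded.
\item The components of $G_C\setminus\beta$, called \emph{children}, have at most $2s$ neighbours.
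\item\label{s3} Boundedly many components $L$ of $G_C\setminus T$ meet $\beta$, and for each of them $\beta\cap L$ is $(q,k)$-tied to $T$ in $G_C$.
\end{enumerate}

\begin{lem}\label{lem:combine}
Given a piece $C$, a split, and sound codes for the children, we can compute sound codes for $C$ in time $\tO(|C|)$. If the codes of the children are exact, then two pieces get equal codes whenever they have an isomorphism that respects the orderings and the splits.
\end{lem}

\begin{proof}
We make several choices, with boundedly many outcomes in total, and compute a code for each outcome. The result is the least of these codes.

Choose an ordering of $T$ that begins with the given ordering of $N(C)$, and an ordering of the components $L$ in~\ref{s3}. Individualise $T$, colour $\beta$ and each $L$, and run colour refinement on $G_C$. By Theorem~\ref{theo:rig}(1), all classes in $\beta$ have size at most $q$. A child meets all classes of its component of $Q\setminus\beta$, and it is adjacent to all neighbouring classes of this component. So the components of $Q\setminus\beta$ have at most $2s$ neighbours.

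For each $L$, obtain $H_L$ from $Q[L]$ by contracting the components outside $\beta$. By Section~\ref{sec:basic}, it has no $K_{2d+2}$ minor. Apply Lemma~\ref{lem:split} with a sufficiently large constant $w'$. If $\tw(H_L)>\ell$, we get a set $C_L$. In this case individualise, in a chosen order, all vertices in those classes of $\beta$ that belong to $N(C_L)$ or are adjacent to a contracted vertex in $N(C_L)$. Their number is bounded. Run colour refinement again. For the new partition, let $Q^\circ$ be the torso of $\beta\setminus D$ in $Q\setminus D$.

\claim1 $Q^\circ$ has bounded tree width.

\cproof As $T\subseteq D$, we can treat each $L$ separately. Let $Y:=\beta\cap L$. If $\tw(H_L)\le\ell$, the partition of $L$ has not changed. Replacing each contracted vertex in a tree decomposition of $H_L$ by its neighbours then gives the bound.

Otherwise let $F$ be one of the two graphs $H_L[N[C_L]]$ and $H_L\setminus N[C_L]$, and let $P$ be the subgraph of $G_C$ induced by the corresponding vertices. We show that $P$ has a $Y$-grid of order $w$, with $w$ as in Theorem~\ref{theo:rig}. Let $g$ be large. If $w'$ is large enough, $F$ yields a $Y$-grid of order $gq^g$ in the first quotient. Keep $g$ of its columns. Over each row and each column lie at most $q$ components in $P$, because classes in $Y$ have size at most $q$. Choose one component over each row. By the pigeonhole principle, there are $g$ of these, $R_1,\ldots,R_g$, and components $R'_1,\ldots,R'_g$ over the columns such that every $R_i$ meets every $R'_j$ in a vertex of $Y$. The sets $R_i\cup R'_j$ form a bramble of order at least $g$. Contract the components of $P\setminus Y$. The bramble still has order at least $g/2s$, since a contracted vertex in a hitting set can be replaced by its neighbours. So the contracted graph has a large grid, and $P$ has a $Y$-grid of order $w$.

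The newly individualised vertices and $T$ form the separator of a separation of $G_C$ that has these two grids on different sides. Both sides are unions of classes. By Theorem~\ref{theo:rig}(2), the new $Q\setminus D$ has no $Y$-grid of order $w$. Thus $Q[L]\setminus D$ has bounded tree width after contracting the components outside $\beta$. Replace the contracted vertices by their neighbours as before.\uend

We now replace the children by constraints on $\beta$. An \emph{arrangement} of a set of classes is a choice of a linear order on each. Group the children by the set $\CS$ of classes that their neighbourhood meets. The union of a group is a union of classes. Let $G_\CS$ be the graph formed by the children in the group, their incident edges, and the classes in $\CS$. An arrangement of $\CS$ orders the vertices in these classes. Its \emph{value} is the multiset that records, for each child in the group, the positions of its neighbours and its code for the induced ordering. Let $v_\CS$ be the least value, and let $\Lambda_\CS$ be the set of arrangements attaining it.

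Let $\mathfrak B$ be the structure on $\beta$ that records the following data:
\begin{itemize}
\item the numbered classes with their sizes and colours, the ordering of $N(C)$, the graphs $Q[\beta]$ and $Q^\circ$, and all pairs $(\CS,v_\CS)$;
\item the edges of $G_C[\beta]$ and, for every $\CS$ and every clique $\CK\subseteq\CS$ of $Q^\circ$, the set of restrictions to $\CK$ of the arrangements in $\Lambda_\CS$.
\end{itemize}
Note that $\CS$ itself need not be a clique of $Q^\circ$. Nevertheless no information is lost.

\claim2 Every isomorphism $\phi\colon\mathfrak B\to\mathfrak B'$ between two such structures extends to an isomorphism of the pieces.

\cproof We extend $\phi$ to one group at a time. Fix $\lambda\in\Lambda_\CS$. As $v_\CS=v'_\CS$, for every $\lambda'\in\Lambda'_\CS$ there is an isomorphism $G_\CS\to G'_\CS$ mapping $\lambda$ to $\lambda'$. Fix one such isomorphism $\psi$. Any other differs from $\psi$ by an automorphism of $G_\CS$ that preserves the classes in $\CS$. By induction on the rounds of colour refinement, this automorphism preserves the classes inside the group as well.

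Let $M$ be a component of $Q\setminus(\beta\cup D)$ in the group. Its nontrivial neighbours form a clique $\CK$ of $Q^\circ$. Since $\phi$ preserves the restrictions to $\CK$, one of the isomorphisms above, say $\psi_M$, agrees with $\phi$ on $\CK$. It agrees with $\psi$ on all trivial classes, and $\psi_M(M)=\psi(M)$. Use $\psi_M$ on each $M$ and $\psi$ on the trivial classes in the group. This bijection preserves adjacency at all vertices of each $M$. It does so at the trivial classes too, as these are joined to any class completely or not at all.\uend

It remains to compute an exact code for $\mathfrak B$. We write down the data of the first kind explicitly; they determine the edges at trivial classes. Everything else lives on a clique of $Q^\circ$. By Claim~1, we can compute a rooted tree decomposition of bounded width of the numbered graph $Q^\circ$. Assign each clique to the topmost bag containing it. Working upwards, compute a \emph{record} for each node and each arrangement of its bag. It consists of the assigned relations, written in the coordinates of the arrangement, and for each child node the least record of an arrangement that agrees on the common classes. By induction, two structures with the same explicit data are isomorphic exactly if their least records at the root are equal.

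All steps are canonical given the choices and the codes of the children, and all take near-linear time.
\end{proof}

\subsection{The Recursion}

\begin{proof}[Proof of Theorem~\ref{theo:iso}]
We compute codes for the components of $G$ and accept if the two input graphs give the same multiset. There are three kinds of pieces.

\case1 \textit{$C$ is unmarked and $|N(C)|>s$.}
Apply Lemma~\ref{lem:step} to $G_C$ with $T_0:=N(C)$; its hypothesis holds by~\eqref{eq:sparse}. This gives a canonical split whose children have at most $s$ neighbours. Compute their codes and apply Lemma~\ref{lem:combine}.

\case2 \textit{$C=C_0$ is unmarked and $|N(C_0)|\le s$.}
Compute the centre $Z$ of $H:=G[C_0]$. The components of $H\setminus Z$ have at most $2s$ neighbours in $G$. Compute their codes recursively, as unmarked pieces, and store them. Then mark $Z$, and let $J:=\torso HZ$.

If we contract each component of $H\setminus Z$ onto a random neighbour, each edge of $J$ appears with probability at least $1/s$. So $J$ has at most $sd|Z|$ edges. The \emph{candidates} are the vertices of minimum degree in $J$ that have the least colour among these. The graph $J$ satisfies the hypothesis of Lemma~\ref{lem:step}, because the components of $J\setminus T$ extend to components of $H\setminus T$ with the same neighbours. So do its subgraphs used below.

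For a candidate $v$, let $R_0$ be its closed neighbourhood in $J$. Apply Lemma~\ref{lem:step} to $J$ with $T_0:=R_0$, and add $N(C_0)$ to $T$ and $\beta$. Children that avoid $Z$ are components of $H\setminus Z$, whose codes we have. The other children keep their marks and are treated in Case~3. Lemma~\ref{lem:combine} now gives a \emph{rooted code} for $v$.

The deterministic algorithm returns the least rooted code. The randomised algorithm, for each ordering of $N(C_0)$, computes the rooted codes of a uniformly random set of $\min\{\nu,\lceil c\sqrt{\nu\log n}\,\rceil\}$ candidates. Here $\nu$ is the number of candidates and $c$ a large constant. If one of these rooted codes has been registered, it returns the code registered with it. Otherwise it returns a new code and registers it with all the sampled rooted codes.

\case3 \textit{$C$ is marked.}
Let $C_0,H,Z,J,R_0$ be as in the instance of Case~2 from which $C$ descends. Then $C':=C\cap Z$ is connected in $J$ and avoids $R_0$, and its neighbourhood $S$ in $J$ has at most $s$ vertices. The graph $J_{C'}$ is determined by the marked graph $G_C$.

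We first show that $S$ is not tight. If $R_0$ were tight, then so would be $R_0\setminus\{v\}$, which separates $v$ from $C'$ in $H$. This contradicts Lemma~\ref{lem:centre}(2). So if $S$ were tight, it would miss a vertex of $R_0$ and separate it from $C'$, again a contradiction.

Hence some $a,a'\in S$ are separated in $H$ by at most $\kappa$ vertices. The ends of an edge of $J$ cannot be separated in this way. So $a,a'$ are also separated by at most $\kappa$ vertices in $J_{C'}[C'\cup\{a,a'\}]$. For every ordered pair in $S$ with the latter property, take the minimum separator closest to $a$. The union $R$ of these separators is a canonical nonempty subset of $C'$ of bounded size. Apply Lemma~\ref{lem:land} to $J[C']$ and $R$, and then Lemma~\ref{lem:step} to $J_{C'}$ with $T_0:=S\cup R^*$. Add $N(C)$ to $T$ and $\beta$, treat the children as in Case~2, and apply Lemma~\ref{lem:combine}.

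\medskip
We must check that $(T,\beta)$ is a split in Cases~2 and~3. Every child has at most $s$ neighbours in $Z$ and at most $s$ in $N(C_0)$. For~\ref{s3}, put $C':=Z$ and $S:=\emptyset$ in Case~2. Let $|X|\le k$, and let $xy$ be an edge of $J_{C'}\setminus X$ with $y\in C'$. The set $X\cup(S\setminus\{x\})$ has at most $\kappa$ vertices, so it does not separate $y$ from $x$ in $H$. A path from $y$ to $x$ avoiding it lies in $G_C\setminus X$. Thus every component of $J_{C'}\setminus X$ lies in a component of $G_C\setminus X$, and~\ref{s3} follows from Lemma~\ref{lem:step}(3).

All codes are sound by Lemma~\ref{lem:combine}. Centres, candidates, and splits are canonical, the splits in Case~2 relative to $v$. So by induction the codes of the deterministic algorithm are exact. For the randomised algorithm, suppose that all codes so far are exact, and consider an instance of Case~2 isomorphic to an earlier one. It gets the right code if its sample meets the image of the sample of the first such instance. This fails with probability at most $e^{-c^2\log n}$. There are $O(n)$ instances of Case~2, as their centres are disjoint. So all codes are exact with probability at least $1-1/n$.

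For the running time, consider a chain $C_1\supset\cdots\supset C_{s+2}$ of successive instances of Case~3. If $|C'_{s+2}|\ge|C'_1|/2$, then by Lemma~\ref{lem:land} the set $C'_{s+2}$ has a neighbour in $C'_i\setminus C'_{i+1}$ for every $i\le s+1$. But it has at most $s$ neighbours in $J$. So the recursion in Case~3 has depth $O(\log n)$. The pieces at each depth are disjoint, and hence one rooted code for $C_0$ costs time $\tO(|C_0|)$.

The recursive calls on unmarked pieces in Case~2 do not depend on the candidate and are made only once. They are on disjoint sets of size at most $|C_0|/2$. So the sizes of all unmarked pieces sum to $O(n\log n)$. Since $\nu\le b\le n$, the total time is $\tO(n\sqrt b)$ for the randomised and $\tO(nb)$ for the deterministic algorithm.
\end{proof}

\section{Conclusions}

Canonical decomposition followed by partition refinement gives a subquadratic isomorphism test for every proper minor-closed class. We have made no attempt to keep the function $f$ small.

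The main open question is whether near-linear time is possible. By our proof, it would suffice to recognise the orbits of the candidates in Case~2 without treating them one at a time. The difficult instances appear to be almost periodic rings and tori, for which the planar algorithms use the embedding. It would also be interesting to remove the randomness from the bound $n^{3/2}$.

\end{document}
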